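# Periodic monopole moduli spaces are complete, and in charge two are gravitational instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foscolo proved that, for generic parameters, the moduli space $\mathcal M_{n,k}$ of charge $k$ $SO(3)$ monopoles on $\mathbb R^2\times S^1$ with $n$ Dirac singularities is either empty or hyperkähler of dimension $4k-4$. Under the same hypothesis we prove, for all $k\ge2$, that it is non-empty, connected and complete, and that its spectral map is a proper Lagrangian fibration. For $k=2$ we prove that it is a gravitational instanton of type ALG or ALG\*, as predicted by Cherkis and Kapustin.

## 1. Introduction

Let $X=\mathbb C\times\mathbb R/2\pi\mathbb Z$, with coordinates $(z=x+iy,t)$ and $r=|z|$. Fix distinct points $p_i=(z_i,t_i)$, $1\le i\le n$. Put $X^*=X\setminus\{p_i\}$ and $Q(z)=\prod(z-z_i)$. Fix a charge $k$ with $k_\infty=2k-n\ge0$ and boundary data $(v,b,q)$ as in [F1, Definition 4.1], with $v>0$ if $k_\infty=0$.

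Let $\mathcal M=\mathcal M_{n,k}$ be Foscolo's moduli space of solutions of $*F_A=d_A\Phi$. We call the parameters *generic* if no solution is reducible. This is the hypothesis of [F1], and it is automatic when $n<k$. We assume it throughout.

### Previous results

* Foscolo [F1] proved that $\mathcal M$ is empty or hyperkähler of dimension $4k-4$. In [F2] he constructed solutions by gluing, for large mass or for $n<2(k-1)$.
* Mochizuki [M] determined the asymptotics of individual periodic monopoles and classified them by parabolic difference modules. Harland [H] described the case $n=0$ by spectral data. These correspondences do not address the $L^2$ metric.
* Cherkis and Kapustin [CK2] predicted on physical grounds that the five spaces $\mathcal M_{n,2}$ are gravitational instantons of quadratic volume growth. Foscolo's papers began a programme to verify this.
* For the Hitchin moduli spaces related to $\mathcal M$ by the Nahm transform [CK1, CK3], there are completeness and ALG/ALG\* theorems [BB, FMSW, CL, Ca]. To my knowledge this transform has not been proved to be an isometry, and completeness of $\mathcal M$ has remained open. We do not use the Nahm transform.

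### New results

A monopole has a spectral curve $\Sigma_P:\ w^2-P(z)w+Q(z)=0$. The polynomial $P$ lies in an affine space $\mathcal B\cong\mathbb C^{k-1}$ of polynomials of degree $k$ (§2.4). Let $\mathcal P:\mathcal M\to\mathcal B$ be the resulting map. Let $\mathcal B^\circ\subset\mathcal B$ be the set where $P^2-4Q$ has simple zeros.

**Theorem A.** *Let $k\ge2$ and $0\le n\le2k$, with generic parameters.*

1. *$\mathcal M_{n,k}$ is a non-empty, connected, complete hyperkähler manifold of dimension $4k-4$.*
2. *In one of its complex structures, $\mathcal P$ is holomorphic, proper and surjective. All its fibres are connected and of pure complex dimension $k-1$.*
3. *$\mathcal P^{-1}(\mathcal B^\circ)$ is dense and is biholomorphic over $\mathcal B^\circ$ to the family of Picard varieties $\operatorname{Pic}^k(\Sigma_P)$. These fibres are Lagrangian.*

**Theorem B.** *For $0\le n\le4$ and generic parameters, $\mathcal M_{n,2}$ is a gravitational instanton: it is complete and $\int|\mathrm{Rm}|^2<\infty$. It is ALG\* of type $I^*_{4-n}$ if $n\le3$. It is ALG of type $I_0^*$, with cone angle $\pi$, if $n=4$.*

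The main new ingredient is a compactness theorem (Theorem 5.1). The top eigenvalue of the Higgs field is the potential of a measure of mass $k$, and the logarithmic moment of this measure controls the whole monopole. That moment is bounded both by $L^2$ distance in $\mathcal M$ and by the size of $P$.

The existence statement, Proposition 6.2, is of the kind proved in [M]. We prove it directly because we need solutions in Foscolo's space with prescribed boundary data. Theorem B identifies the type of the end; we do not compute the continuous parameters of the model metric.

## 2. Preliminaries

We write $\Delta=\sum\partial_j^2$ and let $\rho$ be the distance to a singular point. An *end* is a set $\{r>R\}$. For a function $f$ on $X$, let $f_{\rm av}$ be its mean over $t$, and let $f_\perp=f-f_{\rm av}$. A section on an end is *negligible* if it and all its covariant derivatives are $O(r^{-m})$ for every $m$.

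The Green's function $G$ of [F1, §3] satisfies $\Delta G=2\pi\delta_0$ and $G=-1/(2\rho)+O(1)$ near $0$. Also $G_{\rm av}=\frac1{2\pi}\log r$, and $G_\perp$ decays exponentially. Consequently
$$G\le\tfrac1{2\pi}\log^+r+C,\qquad |G_\perp|\le Ce^{-r/2}/r,\qquad G_\perp\ge-C/\operatorname{dist}(\cdot,0).\tag{2.1}$$
Put $\gamma=\sum G(\cdot-p_i)$. On $\mathfrak{su}(2)$ we use the norm $|\xi|^2=-2\operatorname{tr}\xi^2$, and we write $\phi=|\Phi|$.

### 2.1 Foscolo's results

The background pair $c^0=(A^0,\Phi^0)$ is a charge one Dirac monopole near each $p_i$. On an end it is an abelian monopole with $|\Phi^0|=v+\frac{k_\infty}{2\pi}\log r+O(1/r)$ and $|\Phi^0|_\perp$ negligible.

Fix a small $\delta>0$. Write $W^0,W^1,W^2$ for the spaces $L^2_{\underline\delta-2}$, $W^{1,2}_{\underline\delta-1}$, $\widetilde W^{2,2}_{\underline\delta}$ of [F1]. With $\hat\nabla\xi=(\nabla_{A^0}\xi,[\Phi^0,\xi])$, the conditions defining $W^1$ are
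$$\rho^{-1/2-\delta}(|\xi|+\rho|\hat\nabla\xi|)\in L^2\ \text{ near }p_i,\qquad r^{\delta}(|\xi|+r|\hat\nabla\xi|)\in L^2\ \text{ on the end}.$$
The space $W^0$ has weights $\rho^{1/2-\delta}$ and $r^{1+\delta}$. Put $\mathcal C=c^0+W^1$ and $\mathcal G=\{g:g\cdot c^0\in\mathcal C\}$. Then $\mathcal M$ is the set of solutions in $\mathcal C$ modulo $\mathcal G$. We use the following results from [F1, §§5–8].

**(F1)** Coulomb slices are charts for $\mathcal M$. The tangent space is the $L^2$ kernel of $D=d_2\oplus d_1^*$, where $d_1$ and $d_2$ linearise the gauge action and the equation. It has dimension $4k-4$, and the $L^2$ metric is hyperkähler. Elements of $\mathcal G$ tend at infinity to constant rotations about $\Phi^0$.

**(F2)** $W^2\subset L^\infty$, and the brackets $W^2\times W^j\to W^j$ and $W^1\times W^1\to W^0$ are continuous. At an irreducible monopole, $DD^*:W^2\to W^0$ is an isomorphism and acts as $d_1^*d_1$ on each component. The image of $D^*$ is $L^2$-orthogonal to $\ker D$.

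**(F3)** Every point of $\mathcal M$ has a representative $c^0+\xi$ with $\xi=O(r^{-1-\delta})$ at infinity.

We take representatives smooth on $X^*$.

Any gauge transformation $g$ taking $c^0+\xi\in\mathcal C$ to $c^0+\xi'\in\mathcal C$ belongs to $\mathcal G$. Indeed, $g\cdot c^0-c^0=\xi'-g\xi g^{-1}$, and
$$|\hat\nabla(g\xi g^{-1})|\le|\hat\nabla\xi|+C(|\xi|^2+|\xi'|^2).$$
The right side lies in $W^0$ by the embedding $W^{1,2}\subset L^4$. Here the embedding is used in the cylindrical metric near $p_i$ and for the $t$-invariant diagonal part on the end, and in the flat metric for the other parts.

### 2.2 Mini-holomorphic structure

For a unitary connection with Higgs field $\Phi^E$ on a bundle $E$, put
$$\mathcal D_1=\nabla_x+i\nabla_y,\qquad\mathcal D_2=\nabla_t-i\Phi^E.$$
The Bogomolny equation is equivalent to
$$[\mathcal D_1,\mathcal D_2]=0,\qquad K:=2i(F_{xy}-\nabla_t\Phi^E)=0.$$
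A commuting pair $\mathcal D=(\mathcal D_1,\mathcal D_2)$ is a *mini-holomorphic structure* [M]. It is an invariant holomorphic structure on the flat Kähler surface $X^*\times S^1$. Together with a Hermitian metric it determines the connection and Higgs field, and $K=0$ is the Hermitian Yang–Mills equation.

The *monodromy* $T(z,t)$ is $\mathcal D_2$-parallel transport once round the circle, starting at $(z,t)$. It satisfies $\mathcal DT=0$.

Let $\Lambda$ be the abelian monopole with $i\Phi^\Lambda=\gamma$ and monodromy $Q$. Write Foscolo's $SO(3)$ bundle as $\mathfrak{su}(E)$ with $\det E=\Lambda$. We regard $SO(3)$ monopoles as monopoles on $E$ with determinant $\Lambda$. Elements of $\mathcal G$ lift to $SU(E)$, because by (F1) they lift along a distant $t$-circle, which generates $\pi_1(X^*)$. Since $SU(2)$ is 2-connected, special unitary gauges chosen near the $p_i$ and on an end extend over $X^*$.

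The eigenvalues of $i\Phi^E$ are $\frac12(\gamma\pm\phi)$. Put
$$\lambda=\tfrac12(\gamma+\phi),\qquad P=\operatorname{tr}T.$$
Then $P$ is a holomorphic function of $z\notin\{z_i\}$, and
$$\det T=Q,\qquad\|T\|\le e^{2\pi\lambda_{\rm av}}.\tag{2.2}$$

### 2.3 Local facts

**(L1)** If $\phi\le a$ on a ball in $X^*$ of radius $1/a\le1$, then $|\nabla^j\Phi|\le C_ja^{j+1}$ at its centre.

To see this, rescale to $a=1$. The identity $\Delta\phi^2=2|\nabla\Phi|^2$ bounds the energy on a smaller ball. The associated translation-invariant instanton then has energy $O(s)$ on 4-balls of radius $s$, so Uhlenbeck's $\varepsilon$-regularity [DK, §4.4] applies.

**(L2)** A monopole on a punctured ball lifts through the Hopf map to a circle-invariant instanton $\hat A$ on a punctured 4-ball [K; F1, §5.1]. By Mochizuki and Yoshino [MY], $\hat A$ extends smoothly if and only if the Higgs field is $O(1/\rho)$.

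In that case $2\rho\Phi^E$ lifts to a smooth section. Its covariant derivative is, up to sign, the contraction of $F_{\hat A}$ with the rotation field, and so vanishes at $0$. Its value at $0$ generates the circle action on the fibre. The weights $k_1,k_2$ of this action satisfy $k_1+k_2=1$, and
$$2\rho\phi=|k_1-k_2|+O(\rho).$$

Mini-holomorphic maps lift to invariant holomorphic maps. An equivariant holomorphic frame therefore gives $E\cong\Lambda^{k_1}\oplus\Lambda^{k_2}$ near $p_i$. The $\mathcal D_2$-transport past $p_i$ has elementary divisors $(z-z_i)^{k_1},(z-z_i)^{k_2}$ [CH, MY].

Call the singularity *minimal* if the weights are $(1,0)$. This holds whenever $\limsup2\rho\phi\le1$. For a point of $\mathcal M$, the function $\phi$ is subharmonic, and the mean value inequality on balls of radius $\rho/2$ gives $\phi\le1/(2\rho)+O(\rho^{\delta-1})$. So its singularities are minimal.

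### 2.4 The spectral map

On an end, $c^0$ splits $E$ as $L_+^0\oplus L_-^0$. The monodromies $w_\pm^0(z)$ of the summands are holomorphic, with $w_+^0w_-^0=Q$ and $|w_+^0|\sim e^{\pi v}r^k$. Define
$$\mathcal B=\{P\in\mathbb C[z]:P-w_+^0-w_-^0=O(z^{k-2})\}.$$

For a point of $\mathcal M$, $\lambda$ is bounded near the $p_i$, so $P$ is entire by (2.2). By (F3) and Gronwall's inequality, $T$ differs from the monodromy of $c^0$ by $O(r^{k-1-\delta})$. Hence $P\in\mathcal B$, and this defines $\mathcal P$.

Record a tangent vector by the variation $\zeta=(\zeta_1,\zeta_2)$ of $\mathcal D$. Multiplication of $\zeta$ by $i$ is one of the complex structures of $\mathcal M$. Its holomorphic symplectic form is a constant multiple of
$$\Omega(\zeta,\zeta')=\int\operatorname{tr}(\zeta_1\zeta_2'-\zeta_2\zeta_1').$$
The map $\mathcal P$ is smooth by elliptic regularity in a slice. It is holomorphic because
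$$d\mathcal P(\zeta)(z)=-\int_0^{2\pi}\operatorname{tr}(T\zeta_2)\,dt.\tag{2.3}$$

For $P\in\mathcal B$, the polynomial $P^2-4Q$ has degree $2k$. For large $r$, the roots of $w^2-Pw+Q$ are $w_\pm=w_\pm^0(1+O(z^{-2}))$. Put $\ell=1+k_\infty\log r$. Then
$$\log|w_+/w_-|\ge2\pi c_0\ell\qquad(r\ge R),\tag{2.4}$$
with $c_0>0$ and $R$ uniform for bounded $P$.

Let $L^P_\pm$ be $L^0_\pm$ with the same metric and the same $\mathcal D_1$, but with $\mathcal D_2$ replaced by $\mathcal D_2-\frac1{2\pi}\log(w_\pm/w_\pm^0)$. This is an abelian monopole on an end, with monodromy $w_\pm$. Its Higgs field satisfies $i\Phi=\frac1{2\pi}\log|w_\pm|$ up to a negligible term. The sum $c^P=L_+^P\oplus L_-^P$ differs from $c^0$ by a diagonal term that is $O(r^{-2})$ and has gradient $O(r^{-3})$.

## 3. The measure of a monopole

Call a monopole on $E$ *tame* if its singularities are minimal, $\phi=O(\ell)$ at infinity, and $P\in\mathcal B$. Points of $\mathcal M$ are tame.

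Where $\phi>0$, put $\hat\Phi=\Phi/\phi$ and $\beta=d_A\hat\Phi$. There $\Delta\phi=\phi|\beta|^2$. For a tame monopole, $\lambda$ is subharmonic on $X^*$ and bounded near the $p_i$, so it extends subharmonically to $X$. Define
$$\mu=\tfrac1{2\pi}\Delta\lambda.$$
The function $2\pi\lambda_{\rm av}$ is subharmonic on $\mathbb C$, and its Riesz measure is the projection of $\mu$. It is $O(\log r)$, so $\mu$ is finite. Moreover
$$\lambda_\perp=G_\perp*\mu,\qquad\int_{\{\phi>0\}}\phi|\beta|^2\le4\pi\mu(X).\tag{3.1}$$
The first identity holds because the difference of its two sides is tempered, harmonic and of mean zero in $t$.

For a point of $\mathcal M$ define
$$N=\int_X\log^+|z|\,d\mu.$$
Fix a closed disc $U\subset\mathbb C\setminus\{z_i\}$.

**Proposition 3.1.** *On $\mathcal M$, with constants depending only on the parameters and $U$:*

1. *$\mu(X)=k$, $N<\infty$, and $2\pi\lambda\le k\log^+r+N+C$;*
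2. *$N\le C(1+\|\Phi\|_{L^2(U\times S^1)})$;*
3. *$\big|N-\log^+\sup_U|P|\big|\le C$.*

*Proof.* By (F3), $2\pi\lambda_{\rm av}=\pi v+k\log r+o(1)$. Jensen's formula gives $\mu(X)=k$ and $N<\infty$. The Riesz representation in the plane gives $2\pi\lambda_{\rm av}=\pi v+\int\log|z-z'|\,d\mu$. With (3.1) we obtain
$$\lambda=v/2+G*\mu.$$
Statement (1) now follows from (2.1).

Also by (2.1), the integral $\int_U\sup_t|G(z-z',t)-\frac1{2\pi}\log^+|z'||\,dx\,dy$ is bounded independently of $z'$. Hence
$$\int_U\sup_t\Big|\lambda(z,t)-\frac N{2\pi}\Big|\,dx\,dy\le C.\tag{3.2}$$
This gives (2). Statement (1) and (2.2) give $\log^+\sup_U|P|\le N+C$.

For the reverse inequality we may assume that $N$ is large. By (3.1) and (3.2) there is $z\in U$ such that, on the circle over $z$,
$$\lambda\ge\frac N{2\pi}-C,\qquad\phi\ge\frac N\pi-C,\qquad\int_0^{2\pi}\phi|\beta|^2dt\le C.$$
For large $N$ it follows that $\phi\ge1$ there, and that $a=\frac12|\nabla_t\hat\Phi|$ has integral at most $1/4$ over a period.

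Solve $\mathcal D_2s=0$ along this circle for $t\ge0$. Decompose $s=s_++s_-$ along the eigenlines of $i\Phi^E$, and start with $s_-(0)=0\ne s_+(0)$. The ratio $\theta=|s_-|/|s_+|$ satisfies, almost everywhere,
$$\theta'\le-\phi\theta+a(1+\theta^2),\qquad(\log|s_+|)'\ge\lambda-a\theta.$$
As long as $\theta\le1$, the first inequality gives
$$\theta(t)\le2\int_0^te^{-(t-t')}a(t')\,dt'\le\frac1{2(1-e^{-2\pi})}<1.$$
So $\theta<1$ for all $t\ge0$. The second inequality then shows that the spectral radius of $T(z,0)$ is at least $e^{2\pi\lambda_{\rm av}(z)-1/4}\ge e^{N-C}$. This spectral radius is at most $|P(z)|+|Q(z)|^{1/2}$, which proves (3). ∎

## 4. Uniform asymptotics

An isomorphism of Hermitian bundles is *bi-bounded* if it and its inverse are bounded.

**Proposition 4.1.** *Let $c$ be tame. On some end $\{r>R\}$ there is a flat unitary line bundle $J$, with trivial holonomy in $t$, such that:*

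1. *after a unitary identification preserving determinants, $c$ differs from $(L^P_+\otimes J)\oplus(L_-^P\otimes J^{-1})$ by a negligible term, and the eigenprojections $\Pi_\pm$ of $T$ differ negligibly from the projections to these summands;*
2. *there are bi-bounded mini-holomorphic isomorphisms $L_\pm^P\otimes J^{\pm1}\cong\operatorname{im}\Pi_\pm$.*

*If $[c]\in\mathcal M$, then $J$ is trivial. Moreover $R$ and all the bounds in (1) are uniform on each set $\{N\le N_0\}\subset\mathcal M$.*

*Proof.* The constants below depend only on the bound $\phi\le C\ell$, on bounds for $P$ and $\mu(X)$, and on the rate at which $\mu(|z|>r)$ tends to $0$. On $\{N\le N_0\}$ these are uniform, by Proposition 3.1 and the inequality $\mu(|z|>r)\le N_0/\log r$.

*Step 1: a lower bound for $\phi$.* By (2.2) and (2.4),
$$2\pi\phi_{\rm av}=4\pi\lambda_{\rm av}-\log|Q|\ge\log|w_+/w_-|\ge2\pi c_0\ell.$$
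By (3.1), $\phi=\phi_{\rm av}+2G_\perp*\mu-\gamma_\perp$. Average this over the ball of radius $s=\varepsilon/\ell$ about a distant point. The mean of $1/\operatorname{dist}(\cdot,x')$ over that ball is at most $C/s$ for every $x'$, and at most $C/r$ if $|z(x')|\le r/2$. Also $|\nabla\phi|\le C\ell^2$ by (L1). So (2.1) gives, at the centre,
$$\phi\ge c_0\ell-C\varepsilon\ell-C\varepsilon^{-1}\ell\,\mu(|z|>r/2)-C/r.$$
Choose $\varepsilon$ small and then $R$ large. We obtain $\phi\ge c_1:=c_0/2$ for $r\ge R$.

*Step 2: decay of $\beta$.* Consider the 2-form $\eta=\frac12\langle\hat\Phi,[\beta\wedge\beta]\rangle$, familiar from the 't Hooft tensor. It satisfies $|\eta|\le|\beta|^2$. The form $\beta$ takes values in the plane $\hat\Phi^\perp$, and $d_A\beta=[F_A,\hat\Phi]=\phi[*\beta,\hat\Phi]$. Therefore
$$d\eta=\phi|\beta|^2\,d\mathrm{vol}.$$
Let $m(r)=\int_{|z|>r}\phi|\beta|^2$, which is finite by (3.1). Since $|\beta|^2$ is integrable on the end, Stokes' theorem gives
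$$m(r)\le\int_{|z|=r}|\beta|^2\le-m'(r)/c_1.$$
So $m$ decays exponentially. By (L1) and Step 1, every derivative of $\beta$ is bounded by a power of $\ell$. Interpolation shows that $\beta$ is negligible.

*Step 3: the abelian part.* Let $E_\pm$ be the eigenbundles of $i\Phi^E$, and let $A'$ be the diagonal part of $A$. By Step 2, $A-A'$ is negligible. The monodromies $w_\pm'$ of $(A',\Phi^E)$ on $E_\pm$ satisfy
$$\log|w_+'|=2\pi\lambda_{\rm av},\qquad w_+'w_-'=Q,\qquad|w_+'/w_-'|\ge e^{2\pi c_1}.$$

The $\mathcal D_2$-transports over times at most $2\pi$ grow at most polynomially in $r$, and so do their covariant derivatives. By Duhamel's formula, $T-\operatorname{diag}(w'_+,w'_-)$ is negligible. Hence $w_\pm'-w_\pm$ is negligible. It also follows that $\Pi_\pm=(T-w_\mp)/(w_\pm-w_\mp)$ differs negligibly from the orthogonal projection to $E_\pm$.

The density of $\mu$ on the end is negligible, so $\lambda_\perp$ is negligible by (3.1). Thus $\lambda-\frac1{2\pi}\log|w_+|$ is negligible. The curvature of $E_+$ is $-i*d\lambda$ up to a negligible term. So $\operatorname{Hom}(L_+^P,E_+)$ has negligible curvature $f$.

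Subtract from its connection the negligible primitive $-\int_r^\infty\iota_{\partial_r}f\,dr$ of $f$. The result is a flat bundle $J$, whose $t$-holonomy is $\lim w_+'/w_+=1$. Since $E_-=\Lambda\otimes E_+^{-1}$, this proves (1).

Suppose $[c]\in\mathcal M$. By (F3), the holonomy of $A$ round $\{|z|=r,t=0\}$ differs from that of $A^0$ by $O(r^{-\delta})$, and $E_+$ approaches $L_+^0$. So $J$ is trivial.

*Step 4: proof of (2).* Pull back the mini-holomorphic structure of $\operatorname{im}\Pi_\pm$ to $L^P_\pm\otimes J^{\pm1}$ by $\Pi_\pm$. We get $\mathcal D+(b_1,b_2)$, with $b_1,b_2$ negligible and $\partial_tb_1=2\partial_{\bar z}b_2$. The two monodromies agree, so $(b_2)_{\rm av}=0$.

Let $f_1$ be the $t$-primitive of $b_2$ with mean zero. Then $b_1-2\partial_{\bar z}f_1$ is negligible and independent of $t$. By the Cauchy transform it equals $2\partial_{\bar z}f_2$ for a bounded function $f_2(z)$. The required isomorphism is $e^{-f_1-f_2}\Pi_\pm$. ∎

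## 5. Compactness and completeness

**Theorem 5.1.** *Every sequence in $\mathcal M$ on which $N$ is bounded has a convergent subsequence.*

*Proof.* Let $c_j$ be such a sequence. By Proposition 3.1(1) and (L1), the curvatures and Higgs fields are bounded, with all derivatives, on compact subsets of $X^*$. By Uhlenbeck compactness, a subsequence converges in $C^\infty_{\rm loc}$, modulo gauge, to a monopole $c_\infty$ on $E$. Near $p_i$ we have $\phi_j\le1/(2\rho)+C$. So $c_\infty$ has minimal singularities by (L2).

We next exclude bubbling at $p_i$. Put $h=1/(2\rho)$ and $\Psi=\Phi/h$. Since $h$ is harmonic and $d_A^*d_A\Phi=0$,
$$\Delta(\phi^2/h-h)=2h|\nabla\Psi|^2.$$
At a minimal singularity $\phi^2/h-h$ is bounded, so its Laplacian has no atom at $p_i$. Hence
$$2\int_{\rho<s}h|\nabla\Psi|^2=\int_{\rho=s}\partial_\rho(\phi^2/h-h).\tag{5.1}$$
The left side is a fixed multiple of the Yang–Mills energy of the Hopf lift of the $SO(3)$ monopole over $\{\rho<s\}$.

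Apply (5.1) to $c_j$ and to $c_\infty$. For each small $s$, the energies of the lifts $\hat A_j$ converge to that of $\hat A_\infty$. Choose $s$ so that the latter is below the $\varepsilon$-regularity threshold. Then the curvatures of the $\hat A_j$, with all derivatives, are uniformly bounded on a smaller 4-ball.

Use the radial gauge from the origin, starting with a frame in which the circle action is standard. This gauge is equivariant and descends to the punctured 3-ball, as in [F1, §5.1]. In it $c_j=c^0+\xi_j$ with
$$|\xi_j|+\rho|\hat\nabla\xi_j|\le C.\tag{5.2}$$
On a fixed end, Proposition 4.1 gives gauges in which
$$|\xi_j|+r|\hat\nabla\xi_j|\le Cr^{-2}.\tag{5.3}$$

In all these gauges the higher derivatives are locally uniformly bounded. After passing to a subsequence, the transition functions to the interior gauge converge smoothly on the overlaps. Extend their limits over the interior, using that $SU(2)$ is 2-connected, and cut off the remaining small differences. This gives global gauges in which $\xi_j$ converges in $C^\infty_{\rm loc}$ and satisfies (5.2) and (5.3).

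Since $\delta<1$, dominated convergence shows that $\xi_j$ converges in $W^1$. The gauge transformations used belong to $\mathcal G$ by §2.1. So the subsequence converges in $\mathcal M$. ∎

**Corollary 5.2.** *The $L^2$ metric is complete, and $\mathcal P$ is proper.*

*Proof.* Properness follows from Proposition 3.1(3) and Theorem 5.1.

Infinitesimal gauge transformations do not change $|\Phi|$. Hence the function $\|\Phi\|_{L^2(U\times S^1)}$ is 1-Lipschitz for the $L^2$ metric on $\mathcal M$. By Proposition 3.1(2), $N$ is bounded on metric balls. So closed metric balls are compact. ∎

## 6. Holomorphic data

Translate $t$ and reorder the points so that $0<t_1\le\dots\le t_n<2\pi$.

An *admissible bundle* is a rank two mini-holomorphic bundle $E$ on $X^*$, together with a class of uniformly equivalent Hermitian metrics on an end, such that:

* (i) $E\cong\Lambda\oplus\mathcal O$ near each $p_i$;
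* (ii) $E\cong L^P_+\oplus L^P_-$ bi-boundedly on an end, for some $P\in\mathcal B$;
* (iii) $\det E\cong\Lambda$ on $X^*$, bi-boundedly on an end.

All these isomorphisms are mini-holomorphic. Isomorphisms of admissible bundles are required to be bi-bounded on an end. By (L2) and Proposition 4.1, every point of $\mathcal M$ defines an admissible bundle.

Following Charbonneau and Hurtubise [CH], we describe these bundles on the slice $t=0$. A *triple* $(\mathcal E,T,\mathcal E_\bullet)$ consists of:

* a rank two bundle $\mathcal E$ of degree $0$ on $\mathbb P^1$;
* a map $T:\mathcal E\to\mathcal E(k\infty)$ with $\operatorname{tr}T\in\mathcal B$ and $\det T=Q$;
* a filtration $T\mathcal E=\mathcal E_0\subset\dots\subset\mathcal E_n=\mathcal E$ over $\mathbb C$, with $\mathcal E_i/\mathcal E_{i-1}$ of length one and supported at $z_i$.

Admissible bundles and triples are equivalent. To see this, fix holomorphic frames $s_\pm$ of $L^0_\pm$ on $\{t=0,r>R\}$ whose product extends to a frame of $\Lambda|_{t=0}$. They are also holomorphic frames of $L^P_\pm$ on that slice.

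Given $E$, extend $E|_{t=0}$ over $\infty$ by declaring $s_\pm$ to be a frame, using (ii). Two choices in (ii) differ by an automorphism commuting with the monodromy. Such an automorphism is diagonal, with entries holomorphic and invertible at $\infty$, so the extension $\mathcal E$ is well defined. Condition (iii) says exactly that $\deg\mathcal E=0$. Transport to $t=2\pi$ identifies $E|_t$, for $t_i<t<t_{i+1}$, with a subsheaf $\mathcal E_i$, and (i) gives the quotients. If several $t_i$ coincide, the corresponding $z_i$ are distinct, and we perform the modifications in the order of the indices.

Conversely, given a triple, put $\mathcal E_i$ on the $i$-th slab. Glue the slabs by the inclusions away from the $p_i$, and glue $t=0$ to $t=2\pi$ using $T:\mathcal E_n\cong\mathcal E_0$. The endomorphism $z^{-k}T$ has distinct eigenvalues at $\infty$. Sending an eigenframe there to $s_\pm$ gives (ii) and the class of metrics.

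**Lemma 6.1.** *A point of $\mathcal M$ is determined by its triple, and this triple has only scalar automorphisms.*

*Proof.* Let $g$ be an isomorphism between the admissible bundles of two monopoles. It is bounded on an end. It is bounded near $p_i$ by Hartogs' theorem on the Hopf lift. The Bogomolny equation gives
$$\Delta|g|^2=2|\nabla g|^2+2|\Phi'g-g\Phi|^2.$$
Bounded subharmonic functions on $X^*$ extend to $X$, where they are constant. So $g$ is parallel and intertwines the Higgs fields. By irreducibility, a constant multiple of $g$ is special unitary, and $g$ is scalar if the monopoles coincide. ∎

The next proof follows the method of Uhlenbeck–Yau [UY] and Simpson [S].

**Proposition 6.2.** *Every triple with $\operatorname{tr}T\in\mathcal B^\circ$ comes from a point of $\mathcal M$.*

*Proof.* Let $E$ be the corresponding admissible bundle. Rescale one summand in (i) and (ii) to make these isomorphisms compatible with (iii). Choose a metric $H_0$ that induces the metric of $\Lambda$ and equals the model metrics near the $p_i$ and on an end. Then $K_0=K(H_0)$ is trace-free and compactly supported.

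Exhaust $X^*$ by the domains $X_j=\{r\le j\}\setminus\bigcup B_{1/j}(p_i)$. By Donaldson [D, Theorem 1], the Dirichlet problem for $K(H)=0$ has a unique solution on any compact Kähler manifold with non-empty boundary. Apply this to $X_j\times S^1$ with boundary value $H_0$. By uniqueness, the solution $H_j=H_0e^{s_j}$ is circle-invariant and $\operatorname{tr}s_j=0$.

Let $\pm u_j$ be the eigenvalues of $s_j$, with $u_j\ge0$, and put $m_j=\max u_j$. With norms taken in $H_0$, the standard formulas of [S, §§3, 5] read
$$\Delta\log\operatorname{tr}e^{s}\ge-C|K_0|,\tag{6.1}$$
$$\tfrac12\Delta\operatorname{tr}s^2=\operatorname{tr}(sK_0)+\sum_{a,b}\Upsilon(s_a-s_b)\,|(\mathcal Ds)_{ab}|^2.\tag{6.2}$$
Here the entries are taken in an eigenbasis of $s$, with eigenvalues $s_a$, and $\Upsilon(x)=(e^x-1)/x$.

*The $m_j$ are bounded.* Suppose that $m_j\to\infty$ along a subsequence. The function $f_j=\log\operatorname{tr}e^{s_j}$ lies between $u_j$ and $u_j+\log2$. By (6.1) it attains its maximum on $\operatorname{supp}K_0$. So $(\max f_j-f_j)/m_j$ is non-negative, has Laplacian at most $C/m_j$, and vanishes somewhere in a fixed compact set. The mean value inequality along chains of balls shows that it tends to $0$ in $L^1_{\rm loc}$. Thus $a_j=u_j/m_j\to1$ in $L^1_{\rm loc}$.

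Integrating (6.2) over $X_j$ bounds the integral of its last term by $Cm_j$. We have $\Upsilon(x)\ge1/(1+|x|)$ for all $x$, and $\Upsilon(x)\ge1$ for $x\ge0$. So $\sigma_j=s_j/m_j$ satisfies
$$\|\mathcal D\sigma_j\|^2_{L^2}\le C,\qquad\|(a_j+\sigma_j)(\mathcal D\sigma_j)(a_j-\sigma_j)\|_{L^2}^2\le C/m_j.$$
For Hermitian $\sigma$ we have $|\mathcal D\sigma|^2=|\nabla\sigma|^2+|[\Phi,\sigma]|^2$. A subsequence of $\sigma_j$ therefore converges weakly in $W^{1,2}_{\rm loc}$, and almost everywhere, to some $\sigma$ with
$$\operatorname{tr}\sigma=0,\qquad\sigma^2=1,\qquad(1+\sigma)(\mathcal D\sigma)(1-\sigma)=0.$$

The image of the rank one projection $p=(1-\sigma)/2$ is then $\mathcal D_2$-parallel on almost every $t$-circle. So it is an eigenline of $T$. It follows that $2\operatorname{tr}(Tp)-P$ is a $W^{1,2}_{\rm loc}$ square root of $P^2-4Q$ on $(\mathbb C\setminus\{z_i\})\times S^1$. Its restriction to almost every small horizontal circle round a simple zero of $P^2-4Q$ is continuous. No such continuous square root exists, so the $m_j$ are bounded.

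*The limit.* We use the Bando–Siu interior estimate [BS; JW, Appendix C]. On a ball where the curvature of $H_0$ and its derivatives are bounded, a $C^0$ bound for $s$, with $K(H_0e^s)=0$, bounds all covariant derivatives of $s$ on a smaller ball. So a subsequence of $H_j$ converges smoothly to a solution $H=H_0e^s$ with $s$ bounded.

Apply the same estimate on unit balls in the end, and on rescaled balls of radius $\rho/2$ near $p_i$. It gives $\phi_H=O(\ell)$ and $\phi_H=O(1/\rho)$ respectively. By (L2) and (i), the singularities are minimal. Thus the monopole is tame.

By Proposition 4.1(2) and (ii), the flat bundle $J$ has a holomorphic section on $\{r>R\}$ whose norm is bounded above and away from zero. Write it as $z^\alpha f(z)$, with $\alpha\in\mathbb R$ and $f$ single-valued. Then $|f|\asymp r^{-\alpha}$, which forces $\alpha\in\mathbb Z$. So $J$ is trivial.

Proposition 4.1(1) now gives (5.3), and the radial gauge on the Hopf lift gives (5.2). Extending these gauges over $X^*$ puts the monopole in $\mathcal C$. Since $s$ is bounded, its admissible bundle is $E$. ∎

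**Lemma 6.3.** *Consider a holomorphic family of triples over a complex manifold $Z$. The set $Z'$ of parameters whose triple comes from $\mathcal M$ is open, and the resulting map $Z'\to\mathcal M$ is holomorphic.*

*Proof.* Let $\tau_0\in Z'$ correspond to a monopole $c$ on $E$, written in the gauge of Proposition 4.1. Let $E_\tau$ be the admissible bundles for $\tau$ near $\tau_0$.

Near $z_i$, row and column operations put $\mathcal E_{i-1}\to\mathcal E_i$ in the form $\operatorname{diag}(z-z_i,1)$, holomorphically in $\tau$. This identifies $E_\tau$ with $E$ mini-holomorphically near $p_i$.

Eigenframes at $\infty$ give the isomorphisms (ii), holomorphically in $\tau$. The bundles $L^P_\pm$ have the same underlying smooth bundles for all $P$, so this identifies $E_\tau$ with $E$ smoothly on an end.

Choose these identifications to preserve determinants and to be the identity at $\tau_0$. Extend them over the remaining compact set by a partition of unity, and divide there by the square root of the determinant.

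The operators of $E_\tau$ become $\mathcal D+\zeta_\tau$. Here $\zeta_\tau$ is trace-free, holomorphic in $\tau$, and zero near the $p_i$. On the end,
$$\zeta_\tau=\Big(0,\ -\frac1{2\pi}\log\frac{w_+(\tau)}{w_+(\tau_0)}\,(\Pi_+-\Pi_-)\Big).$$
The logarithm is $O(z^{-2})$. By Proposition 4.1(1), $\tau\mapsto c_\tau=c+\zeta_\tau$ is therefore a holomorphic map into $\mathcal C$. Each $c_\tau$ satisfies $[\mathcal D_1,\mathcal D_2]=0$.

For $u\in W^2$, let $e^{iu}$ act by conjugation on $\mathcal D$. By (F2), the map $(u,\tau)\mapsto K(e^{iu}\cdot c_\tau)$ is smooth into $W^0$. Its $u$-derivative at $(0,\tau_0)$ is a non-zero multiple of the isomorphism $d_1^*d_1$. The implicit function theorem gives monopoles $e^{iu(\tau)}\cdot c_\tau\in\mathcal C$ depending smoothly on $\tau$.

The section $u(\tau)$ is bounded, and it is smooth on $X^*$ by elliptic regularity. So these monopoles have admissible bundles $E_\tau$. The differential at $\tau_0$ of the map to $\mathcal M$ is the orthogonal projection of $d\zeta$ to $\ker D$, which is complex linear. By Lemma 6.1 the map is independent of the choices made, so it is holomorphic. ∎

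## 7. Proof of Theorem A

**Lemma 7.1.** *Every fibre of $\mathcal P$ has complex dimension at most $k-1$.*

*Proof.* Fix $P$. For a triple with trace $P$, write $T-P/2=fT'$. Here $f$ is monic of degree $d$, and $T':\mathcal E\to\mathcal E(k-d)$ vanishes nowhere. Since $f^2$ divides $P^2-4Q$, there are finitely many possibilities for $f$, and $d\le k$.

At every point $T'$ has a cyclic vector. So, as in [BNR], $(\mathcal E,T')$ is the direct image of a line bundle on the reduced curve
$$\Sigma'=\{4y^2=(P^2-4Q)/f^2\}\subset\operatorname{Tot}\mathcal O(k-d).$$
By the exponential sequence, these line bundles lie in countably many holomorphic families parametrised by $H^1(\Sigma',\mathcal O)$. This space is $H^1(\mathbb P^1,\mathcal O(d-k))$, of dimension $\max(k-d-1,0)$. Using Čech cocycles for the standard cover of $\mathbb P^1$, we may take $(\mathcal E,T)|_{\mathbb C}$ constant in each family.

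It remains to count the filtrations. Let $a$ be a root of $Q$ of multiplicity $m_a$, and let $j_a$ be the order of vanishing of $T$ at $a$. Then $j_a\le\operatorname{ord}_af$. On the stalk of $\operatorname{coker}T$ at $a$, multiplication by $z-a$ has Jordan type $(m_a-j_a,j_a)$, with $m_a-j_a\ge j_a$. Its invariant complete flags form a projective variety of dimension $j_a$ [Sp]. The filtrations form the product $Y$ of these varieties, so $\dim Y\le d$.

Stratify $Y$ by iterated singular loci. If $d<k$, we obtain countably many families over manifolds of dimension at most $(k-d-1)+d=k-1$.

If $d=k$, the families are parametrised by strata of $Y$, of dimension at most $k$. In this case the group $\exp(\mathbb CT')$ acts by automorphisms of $(\mathcal E,T)$ and preserves the strata. By Lemma 6.1, it fixes no filtration that comes from a monopole. The map of Lemma 6.3 is constant on its orbits, so that map has rank at most $k-1$.

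Thus the analytic set $\mathcal P^{-1}(P)$ is covered by the images of countably many holomorphic maps of rank at most $k-1$. ∎

Now let $k\ge2$. Then $\mathcal B$ is invariant under adding constants. Suppose that $(P+c)^2-4Q$ has a multiple root. Either $c=-P(z_i)$ for some $i$, or $c$ is a critical value of a branch of $-P\pm2\sqrt Q$. Each branch is non-constant, since it grows like $z^k$. So only finitely many $c$ occur. Hence $\mathcal B^\circ$ is a non-empty Zariski open set, and in particular it is connected.

For $P\in\mathcal B^\circ$, the curve $\Sigma_P\subset\operatorname{Tot}\mathcal O(k)$ is smooth of genus $k-1$. In the notation above $f=1$, so the filtration exists and is unique. Triples with trace $P$ therefore correspond bijectively to line bundles of degree $k$ on $\Sigma_P$.

Local Poincaré bundles, Proposition 6.2, and Lemmas 6.1 and 6.3 now give a holomorphic bijection
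$$\operatorname{Pic}^k(\Sigma/\mathcal B^\circ)\longrightarrow\mathcal P^{-1}(\mathcal B^\circ).$$
It is a biholomorphism. So $\mathcal P^{-1}(\mathcal B^\circ)$ is non-empty and connected.

By Lemma 7.1, its complement is an analytic set of dimension at most $(k-2)+(k-1)<2k-2$. Hence it is dense, and $\mathcal M$ is connected.

Completeness and properness are Corollary 5.2. The image of $\mathcal P$ is closed and dense, so $\mathcal P$ is onto. Every component of a fibre has dimension at least $k-1$, hence exactly $k-1$. The general fibre is connected and $\mathcal B$ is smooth, so all fibres are connected by Stein factorisation.

It remains to prove the Lagrangian property. Let $\chi\in C_c^\infty(\mathbb C\setminus\{z_i\})$ and $\zeta=(\chi(T-P/2),0)$. Since $\mathcal D_2T=0$, $\zeta$ solves the linearisation of $[\mathcal D_1,\mathcal D_2]=0$. By (F2), its projection to $\ker D$ has the form $\zeta^H=\zeta-\mathcal Du$ with $u\in W^2\otimes\mathbb C$. By (2.3), for all $\zeta'\in\ker D$,
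$$\Omega(\zeta^H,\zeta')=-\int_{\mathbb C}\chi\,d\mathcal P(\zeta'),\qquad d\mathcal P(\zeta^H)=0.$$
So the Hamiltonian vector fields of all affine functions on $\mathcal B$ are tangent to the fibres. The fibres over $\mathcal B^\circ$ are therefore coisotropic. They have half the dimension of $\mathcal M$, so they are Lagrangian. ∎

## 8. Proof of Theorem B

We need a criterion for finite energy. The relation between energy and topology for Ricci-flat 4-manifolds is the subject of the recent preprint [O]. We do not use it, and we claim no priority for the following special criterion.

**Proposition 8.1.** *Let $M$ be a complete Ricci-flat Kähler surface. Suppose there is a proper holomorphic function $u:M\to\mathbb C$ whose critical values form a bounded set. Then $\int_M|\mathrm{Rm}|^2<\infty$.*

*Proof.* Scale $u$ so that its critical values lie in the unit disc, and put $h=\log|u|$. On $\{h>0\}$, $h$ is pluriharmonic and $\alpha=\partial h$ is a nowhere vanishing holomorphic 1-form.

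Let $R$ be the curvature of $\Lambda^{1,0}M$. It is trace-free and anti-self-dual. So $\operatorname{tr}(R\wedge R)$ is a non-zero constant multiple of $|\mathrm{Rm}|^2d\mathrm{vol}$.

We first recall the Bott–Chern transgression. Let $S\subset\Lambda^{1,0}$ be the line bundle spanned by $\alpha$, and put $f=\log|\alpha|^2$. The curvature of $S$ is $R_S=\bar\partial\partial f$, and that of the quotient is $-R_S$. Let $b$ be the second fundamental form, of type $(1,0)$, and put $\vartheta=b\wedge b^*$. In the orthogonal splitting,
$$R=\begin{pmatrix}R_S+\vartheta&-\partial b^*\\ \bar\partial b&-R_S-\vartheta\end{pmatrix},\qquad\partial b=0,\qquad\vartheta^2=0,$$
where derivatives of $b$ and $b^*$ are covariant. Also $\partial\bar\partial\vartheta=-2R_S\wedge\vartheta+\bar\partial b\wedge\partial b^*$. Therefore
$$\operatorname{tr}(R\wedge R)=2R_S^2-2\partial\bar\partial\vartheta=-2\partial\bar\partial\Theta,\qquad\Theta=\partial f\wedge\bar\partial f+\vartheta.$$
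Note that $|\Theta|\le C|\nabla^2h|^2/|\nabla h|^2$.

Let $\chi_0$ be a cutoff equal to $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $\chi$ be a cutoff equal to $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$. For large $L$, integrate the last identity against $\chi_0(h)\chi(h/L)$ and integrate by parts twice. Since $\partial\bar\partial\chi(h/L)=L^{-2}\chi''\,\alpha\wedge\bar\alpha$, we get
$$\int_{2\le h\le2L}|\mathrm{Rm}|^2\le C+CL^{-2}\int_{2L\le h\le3L}|\nabla^2h|^2.$$

Next integrate Bochner's formula $\Delta|\nabla h|^2=2|\nabla^2h|^2$ against a cutoff function of $h/L$. Since $h$ is harmonic, this gives
$$\int_{2L\le h\le3L}|\nabla^2h|^2\le CL^{-2}\int_{L\le h\le4L}|\nabla h|^4.$$

By completeness, the closed unit neighbourhood of $\{|u|\le1\}$ is compact. So for large $L$, $h$ is positive and harmonic on the unit ball about any point of $\{h\ge L\}$. The Cheng–Yau gradient estimate [CY] gives $|\nabla h|\le Ch$ at such points.

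The flux $\int_{h=s}|\nabla h|$ is independent of $s>0$. By the coarea formula, $\int_{L\le h\le4L}|\nabla h|^2=O(L)$. Combining these estimates,
$$\int_{2\le h\le2L}|\mathrm{Rm}|^2\le C+CL^{-4}\cdot L^2\cdot L.$$
Let $L\to\infty$. ∎

Let $k=2$. Then $\mathcal B=\{\kappa z^2+\kappa'z+u:u\in\mathbb C\}$, where $\kappa\ne0$, and $\kappa^2\ne4$ if $n=4$. By Theorem A, $\mathcal M$ is complete and $u$ is a proper holomorphic function on it with finitely many critical values. By Proposition 8.1, $\mathcal M$ is a gravitational instanton.

*The monodromy at infinity.* By Theorem A, the end of $\mathcal M$ is the product of a half-line with a torus bundle over a circle. Its monodromy is that of the curves $y^2=P^2-4Q$ round $u=\infty$.

The Jacobians of these curves have Weierstrass coefficients $g_2,g_3$ proportional to the classical invariants of the quartic $P^2-4Q=az^4+bz^3+cz^2+dz+e$, namely
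$$12ae-3bd+c^2\qquad\text{and}\qquad72ace+9bcd-27ad^2-27b^2e-2c^3.$$
As polynomials in $u$, these have degrees at most $2$ and $3$. If $n\le3$, the first is $16\kappa^2u^2+O(u)$.

We compute the degree of the discriminant from the roots of the quartic as $u\to\infty$.

* If $n=4$, the four roots have mutual distances $\asymp|u|^{1/2}$.
* If $n\le3$, solving $P=\pm2\sqrt Q$ gives a pair of roots near each zero of $P$. The two pairs are $\asymp|u|^{1/2}$ apart, and the roots within a pair are $\asymp|u|^{n/4-1/2}$ apart.

In both cases the discriminant has degree $n+2$.

Regard $g_2$, $g_3$ and the discriminant as sections of $\mathcal O(4)$, $\mathcal O(6)$ and $\mathcal O(12)$. Their orders of vanishing at $u=\infty$ are $(2,3,10-n)$ if $n\le3$, and $(\ge2,\ge3,6)$ if $n=4$. This is Kodaira type $I^*_{4-n}$. So the fundamental group of the end is
$$\Gamma=\mathbb Z^2\rtimes\mathbb Z,\qquad\text{with monodromy }-\begin{pmatrix}1&4-n\\0&1\end{pmatrix}.$$
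It is non-abelian, contains $\mathbb Z^2$, and has first Betti number one.

*The type of the end.* A complete flat hyperkähler 4-manifold is a quotient of $\mathbb R^4$ by translations, so its ends have abelian fundamental group. Hence $\mathcal M$ is not flat. By Sun and Zhang [SZ, Theorem 1.2], a non-flat gravitational instanton is ALE, ALF, ALG, ALG\*, ALH or ALH\*.

ALE and ALF ends have virtually cyclic fundamental group. ALH and ALH\* ends have first Betti number $3$ and $2$. So $\mathcal M$ is ALG or ALG\*.

The cross-section of either model is a torus bundle over a circle. Its monodromy is the finite-order rotation by the cone angle in the ALG case, and has infinite order in the ALG\* case. The subgroup $\mathbb Z^2$ is the kernel of $\Gamma\to H_1(\Gamma;\mathbb Q)$, so $\Gamma$ determines the monodromy up to conjugacy and inversion.

Thus $\mathcal M$ is ALG with cone angle $\pi$ if $n=4$, and ALG\* of type $I^*_{4-n}$ if $n\le3$. ∎

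## References

[BB] O. Biquard, P. Boalch, *Wild non-abelian Hodge theory on curves*, Compos. Math. 140 (2004).

[BNR] A. Beauville, M. S. Narasimhan, S. Ramanan, *Spectral curves and the generalised theta divisor*, J. Reine Angew. Math. 398 (1989).

[BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

[Ca] S. Cao, *Periods, isomonodromy, and modularity of ALG/ALG\* gravitational instantons*, arXiv:2611.25623.

[CH] B. Charbonneau, J. Hurtubise, *Singular Hermitian–Einstein monopoles on the product of a circle and a Riemann surface*, IMRN (2011).

[CK1] S. Cherkis, A. Kapustin, *Nahm transform for periodic monopoles and N=2 super Yang–Mills theory*, Comm. Math. Phys. 218 (2001).

[CK2] S. Cherkis, A. Kapustin, *Hyper-Kähler metrics from periodic monopoles*, Phys. Rev. D 65 (2002).

[CK3] S. Cherkis, A. Kapustin, *Periodic monopoles with singularities and N=2 super-QCD*, Comm. Math. Phys. 234 (2003).

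[CL] G. Chen, N. Li, *Asymptotic geometry of the moduli space of rank two irregular Higgs bundles over the projective line*, arXiv:2206.11883.

[CY] S.-Y. Cheng, S.-T. Yau, *Differential equations on Riemannian manifolds and their geometric applications*, Comm. Pure Appl. Math. 28 (1975).

[D] S. K. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[DK] S. K. Donaldson, P. B. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[F1] L. Foscolo, *Deformation theory of periodic monopoles (with singularities)*, arXiv:1411.6946.

[F2] L. Foscolo, *A gluing construction for periodic monopoles*, arXiv:1411.6951.

[FMSW] L. Fredrickson, R. Mazzeo, J. Swoboda, H. Weiss, *Asymptotic geometry of the moduli space of parabolic SL(2,ℂ)-Higgs bundles*, J. London Math. Soc. 106 (2022).

[H] D. Harland, *Parabolic Higgs bundles and cyclic monopole chains*, arXiv:2012.01083.

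[JW] A. Jacob, T. Walpuski, *Hermitian Yang–Mills metrics on reflexive sheaves over asymptotically cylindrical Kähler manifolds*, Comm. PDE 43 (2018).

[K] P. B. Kronheimer, *Monopoles and Taub-NUT metrics*, M.Sc. dissertation, Oxford, 1985.

[M] T. Mochizuki, *Periodic monopoles and difference modules*, arXiv:1712.08981.

[MY] T. Mochizuki, M. Yoshino, *Some characterizations of Dirac type singularity of monopoles*, arXiv:1702.06268.

[O] T. Ozuch, *Energy and topology of Ricci-flat 4-manifolds*, arXiv:2611.33132.

[S] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

[Sp] N. Spaltenstein, *The fixed point set of a unipotent transformation on the flag manifold*, Indag. Math. 38 (1976).

[SZ] S. Sun, R. Zhang, *Collapsing geometry of hyperkähler 4-manifolds and applications*, Acta Math. 233 (2024); arXiv:2108.12991.

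[UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian–Yang–Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).
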